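# Lipschitz Calabi quasimorphisms on surfaces of higher genus and on irrational ruled surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Floer-theoretic criteria of Entov–Polterovich, Ostrover, Usher and Fukaya–Oh–Ohta–Ono for a Calabi quasimorphism require a field factor in the quantum cohomology of $M$. We show that a field factor for a Hilbert scheme of points of $M$ already yields a Hofer-Lipschitz quasimorphism with the Calabi property on small sets. We deduce that the Hamiltonian group of every closed surface of genus at least two carries a Hofer-Lipschitz Calabi quasimorphism. We also obtain Hofer-Lipschitz quasimorphisms, Calabi on small sets, for every symplectic form on every $S^2$-bundle over such a surface.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. A Hamiltonian $H:[0,1]\times M\to\mathbb R$ generates a flow $\phi_H^t$ and an element $\tilde\phi_H$ of the universal cover $\widetilde{\mathrm{Ham}}(M)$. We write $\|\cdot\|$ for the sup norm.

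A homogeneous quasimorphism $\mu$ on $\widetilde{\mathrm{Ham}}(M)$ is *Lipschitz* if
$$|\mu(\tilde\phi_H)-\mu(\tilde\phi_K)|\le \mathrm{const}\cdot\int_0^1\|H_t-K_t\|\,dt .$$
It is *Calabi on* an open set $U$ if $\mu(\tilde\phi_H)=\int_0^1\!\int_M H_t\,\omega^n dt$ for every $H$ compactly supported in $[0,1]\times U$.

Call $U$ *$d$-displaceable* if there are $\theta_1,\dots,\theta_d\in\mathrm{Ham}(M)$ with $U,\theta_1U,\dots,\theta_dU$ pairwise disjoint. All sufficiently small balls have this property. Call $\mu$ *$d$-Calabi* if it is Calabi on every $d$-displaceable open set. Such a $\mu$ is non-zero. The $1$-Calabi quasimorphisms are the Calabi quasimorphisms of [EP1, O].

### Previous results

Entov and Polterovich [EP1] constructed Lipschitz Calabi quasimorphisms for monotone manifolds with semisimple quantum homology. Ostrover [O] extended the criterion to a class of non-monotone manifolds and applied it to the $S^2$-bundles over $S^2$ with rational symplectic forms. Semisimplicity was then weakened to the existence of one field factor ([EP2], following McDuff; see also [OT]).

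The strongest criterion of this kind is due to Usher [U] and Fukaya–Oh–Ohta–Ono [FOOO]: a field factor in some bulk deformation of the quantum cohomology of $M$ suffices. This covers all toric manifolds and all blow-ups at a point. Borman [Bo] showed that such quasimorphisms pass to certain symplectic reductions.

On surfaces of higher genus, Calabi quasimorphisms were constructed by Py [Py] and Brandenbursky [Br], without the Lipschitz property. Khanevsky [Kh] showed that many known quasimorphisms on surfaces are not Hofer continuous, and noted that the known continuous ones all live in genus zero. The later examples of [CGHMSS] also live in genus zero. To my knowledge, no non-zero Hofer-continuous homogeneous quasimorphism was known for a closed surface of positive genus, or for an $S^2$-bundle over one.

The criteria above cannot apply to a curve of positive genus, or to a projective bundle over it. The fibre class $F$ vanishes on spheres, so $F*\,=F\cup$ for every bulk deformation. The kernel of this operator on even cohomology is the ideal $(F)$, whose square is zero. A field factor would be killed by the nilpotent $F$, so it would lie in $(F)$, which is impossible.

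### New results

**Theorem A.** Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ with an area form. Then $\mathrm{Ham}(\Sigma)$ carries a Lipschitz homogeneous Calabi quasimorphism. It is also Calabi on every disc and on every non-separating annulus, whatever their area.

**Theorem B.** Let $M$ be an oriented $S^2$-bundle over a closed oriented surface of genus $g\ge 2$, with any symplectic form. Then $\widetilde{\mathrm{Ham}}(M)$ carries a Lipschitz homogeneous $(2g-2)$-Calabi quasimorphism. For $g=2$ the same holds for every holomorphic projective bundle $\mathbb P(V)$ over the curve, of any dimension and with any Kähler form.

Both theorems come from a new criterion. Let $M^{[d]}$ be the Hilbert scheme of $d$ points on a connected projective manifold $M$ of complex dimension $n$. It is smooth and irreducible if $n\le2$ or $d\le3$.

**Theorem C.** Assume $n\le 2$ or $d\le3$. Suppose that the generic big quantum cohomology of $M^{[d]}$ has a field factor, that is, $\nu(M^{[d]})>0$ in the notation of §2. Then, for every Kähler form on $M$, the group $\widetilde{\mathrm{Ham}}(M)$ carries a Lipschitz homogeneous $d$-Calabi quasimorphism.

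The case $d=1$ is the criterion of [U, FOOO] for projective manifolds. Combining Theorem B with the known toric and blow-up cases gives the following.

**Corollary.** Every closed rational or ruled symplectic four-manifold, minimal or not, admits a Lipschitz homogeneous quasimorphism on $\widetilde{\mathrm{Ham}}$ that is Calabi on small balls, except possibly the $S^2$-bundles over the torus.

Two things are left open. The method gives nothing in genus one. In Theorem B, unlike Theorem A, I do not prove the Calabi property on all displaceable sets.

### Method

Symplectomorphisms of $M$ do not act smoothly on $M^{[d]}$. We construct Kähler forms $\Omega_j$ on $M^{[d]}$ for which the Poisson algebra of $M$ acts asymptotically (§3). The quasimorphisms of $(M^{[d]},\Omega_j)$ have uniformly bounded defect (§2), so they have a limit (§4). For a curve, a field factor appears at $d=2g-2$, supported on the canonical linear system (§5). A computation in the Grothendieck ring of varieties transfers it to ruled surfaces (§6).

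The use of symmetric products in this subject goes back to [MS, PS, CGHMSS]; see [MSS] for an orbifold version. Smoothed symplectic forms on symmetric products of curves appear in [Pe], following Varouchas. The decomposition theorems of [I, IK] are used only for Theorem B.

**Notation.** The Hamiltonian vector field of $f$ is $\xi_f$, and $\{f,f'\}=\xi_ff'$. We put $(H\#K)_t=H_t+K_t\circ(\phi^t_H)^{-1}$ and $\bar H_t=-H_t\circ\phi_H^t$. These generate the product flow and the inverse flow.

## 2. Field factors and a uniform bound on the defect

Let $X$ be a connected projective manifold. We use the even part of its quantum cohomology, a commutative Frobenius algebra with $\int a*a'=\int_Xa\cup a'$. Algebraic and symplectic Gromov–Witten invariants agree [LT].

The big quantum product does not depend on the $H^0$-component of the parameter, so write the parameter as $t=t_2+t_+\in H^2\oplus H^{\mathrm{ev},\ge4}$. By the divisor and dimension axioms, the structure constants are formal series
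$$\sum_\beta P_\beta(t_+)\,e^{t_2\cdot\beta}\,q^\beta. \tag{2.1}$$
Here $\beta$ runs over effective curve classes modulo torsion, and the $P_\beta$ are polynomials. The structure constants generate a $\mathbb C$-algebra $R_X$, which is a domain.

Let $\nu(X)$ be the number of one-dimensional direct factors of the big quantum cohomology over an algebraic closure of $\operatorname{Frac}R_X$. We detect these factors with the Euler element, as in [Ab].

**Lemma 2.1.** Let $A$ be a finite-dimensional commutative Frobenius algebra over an algebraically closed field. Let $e_1,\dots,e_\nu$ be the units of its one-dimensional factors, and put $\Delta_i=1/\int e_i$. Define $\mathcal E\in A$ by $\int\mathcal Ea=\operatorname{tr}(a)$, the trace of multiplication by $a$. Then $\mathcal E^2=\sum\Delta_i^2e_i$.

*Proof.* We may assume that $A$ is local, with maximal ideal $\mathfrak m$. If $\mathfrak m=0$, the claim is clear. Otherwise, the trace vanishes on $\mathfrak m$, so $\mathcal E\mathfrak m=0$ by non-degeneracy. Then $\mathcal E$ is not a unit. Hence $\mathcal E\in\mathfrak m$ and $\mathcal E^2=0$. ∎

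So $\nu(X)$ is the rank of a matrix over $R_X$, namely multiplication by $\mathcal E^2$. The number of one-dimensional factors is therefore unchanged by an injective base change, and it can only drop under specialization.

Let $\Lambda=\{\sum a_iT^{\lambda_i}:a_i\in\mathbb C,\ \lambda_i\to+\infty\}$ be the Novikov field. It is algebraically closed and has the valuation $v(T^\lambda)=\lambda$. For a Kähler form $\Omega$ and a complex bulk class $b$, the substitution $t=b$, $q^\beta=T^{\Omega(\beta)}$ gives a $\Lambda$-algebra $QH_b(X,\Omega)$. If $\Lambda e$ is a one-dimensional factor with unit $e$, put $\Delta(e)=1/\int e$.

**Lemma 2.2.** If $\nu(X)>0$, there is a class $\beta_0$ with the following property. For every Kähler form $\Omega$, some $QH_b(X,\Omega)$ has a factor $\Lambda e$ with $v(\Delta(e))\le\Omega(\beta_0)$.

*Proof.* By Lemma 2.1 and Newton's identities, $\operatorname{tr}(\mathcal E^{2h})$ is a non-zero series (2.1) for some $h\ge1$. Choose $\beta_0$ with $P_{\beta_0}\ne0$.

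After specialization, the coefficient of $T^{\Omega(\beta_0)}$ is the finite sum of the terms $P_\beta(b_+)e^{b_2\cdot\beta}$ with $\Omega(\beta)=\Omega(\beta_0)$. Distinct exponentials are linearly independent, so this sum is non-zero for some $b$. For that $b$, Lemma 2.1 gives $v(\sum_i\Delta(e_i)^{2h})\le\Omega(\beta_0)$. Since $\Omega(\beta_0)\geq0$, one of the $e_i$ works. ∎

The next proposition is the construction of [EP1, O, U, FOOO], with the defect made explicit.

**Proposition 2.3.** A factor $\Lambda e$ of $QH_b(X,\Omega)$ gives a real functional $\zeta$ on Hamiltonians on $X$ with the following properties, where $C=4v(\Delta(e))$.

- **(Z1)** $\int_0^1\min(H_t-K_t)\,dt\le\zeta(H)-\zeta(K)\le\int_0^1\max(H_t-K_t)\,dt$.
- **(Z2)** $\zeta(H)$ depends only on $\tilde\phi_H$ and on the integral of $H$ over space and time.
- **(Z3)** If $H$ is $1$-periodic in time and $H^{(k)}_t=kH_{kt}$, then $\zeta(H^{(k)})=k\zeta(H)$ for $k\ge1$.
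- **(Z4)** $|\zeta(H\#K)-\zeta(H)-\zeta(K)|\le C$.
- **(Z5)** $\zeta(H\circ\theta)=\zeta(H)$ for $\theta$ in the identity component $\mathrm{Symp}_0$ of the symplectomorphism group.
- **(Z6)** $\zeta(F)=0$ if $F$ is time-independent and has displaceable support.

*Proof.* We use the bulk-deformed spectral invariants $c(a,H)$ of [FOOO] (see also [U]). With the usual choice of signs, they satisfy (Z1), (Z2), (Z5) and
$$c(a,0)=-v(a),\qquad c(\lambda a,H)=c(a,H)-v(\lambda),$$
$$c(a*a',H\#K)\le c(a,H)+c(a',K),$$
$$c(a,H)=-\inf\Big\{c(a',\bar H):\ \textstyle\int a*a'\text{ has non-zero constant term}\Big\}.$$

Write $\Delta=\Delta(e)$ and $a*e=\chi(a)e$. If $a$ has complex coefficients, then $\chi(a)$ is an eigenvalue of a matrix over the valuation ring, so $v(\chi(a))\ge0$. Since $\int a\cup e=\chi(a)/\Delta$, it follows that $v(e)\ge-v(\Delta)$.

If $\int e*a'$ has non-zero constant term, then $v(\chi(a'))\le v(\Delta)$. Hence
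$$c(a',\bar H)\ge c(a'*e,\bar H)-c(e,0)\ge c(e,\bar H)-2v(\Delta).$$
Duality gives $c(e,H)+c(e,\bar H)\le2v(\Delta)$. With the triangle inequality, this shows that $c(e,\cdot)$ is a quasimorphism on $\widetilde{\mathrm{Ham}}(X)\times\mathbb R$ of defect at most $2v(\Delta)$.

Its homogenization $\zeta$ has at most twice that defect and satisfies (Z1)–(Z5). Property (Z6) is the Calabi property proved in [U, FOOO]. ∎

By (Z1), $\zeta$ extends to continuous Hamiltonians, and (Z1), (Z3), (Z5), (Z6) persist. For time-independent $F$ we have $\zeta(sF)=s\zeta(F)$ for all $s\in\mathbb R$.

For Theorem A we also need a result of Mak–Sun–Varolgunes [MSV, §1], who credit its deduction from their main theorem to Dickstein, Ganor, Polterovich and Zapolsky.

- **(Z7)** If $b=0$, then $\zeta(F^2)=\zeta(F)^2$ for all $F\in C(X)$.

## 3. Lifting the Poisson bracket to the Hilbert scheme

Let $M$ be a connected projective manifold with $n\le2$ or $d\le3$, and let $\omega$ be a Kähler form on it.

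We may assume that $\omega$ is real-analytic. Indeed, the differences of local potentials $\psi_i$ are pluriharmonic, so they form a real-analytic cocycle. By Grauert's theorem [Gr] and Cartan's Theorem B, we can write $\psi_i-\psi_k=a_i-a_k$ with the $a_i$ real-analytic. Approximating the global function $\psi_i-a_i$ in $C^2$ by a real-analytic function gives a cohomologous real-analytic Kähler form. By Moser's theorem, this form is symplectomorphic to $\omega$.

Put $X=M^{[d]}$ and $M^{(d)}=M^d/S_d$, and let $\pi:X\to M^{(d)}$ be the Hilbert–Chow map. For a function $f$ on an open subset of $M$, put
$$\hat f(x_1+\dots+x_d)=f(x_1)+\dots+f(x_d).$$
We regard functions on $M^{(d)}$ as functions on $X$ through $\pi$. For smooth $f$, the function $\hat f$ is in general only continuous.

**Proposition 3.1.** There are

- Kähler forms $\Omega_j$ on $X$ with bounded cohomology classes,
- continuous linear maps $Q_j:C^\infty(M)\to C^\infty(X)$, and
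- continuous linear maps $\xi\mapsto\xi^j$ from symplectic vector fields on $M$ to symplectic vector fields on $(X,\Omega_j)$, with $(\xi_f)^j=\xi_{Q_jf}$,

such that
$$\|Q_jf-\hat f\|\to0,\qquad\|\xi^j(Q_jf)-\widehat{\xi f}\|\to0,$$
uniformly for $f$ and $\xi$ in $C^\infty$-compact sets.

The Kähler potentials will be Gram determinants of coherent states, in the spirit of Berezin quantization. At scale $\varepsilon$, a smooth function is almost linear on each cluster of points, and linear functions generate exact symmetries of the flat model.

### 3.1. Kernels

A *kernel* on an open set $U$ is a function $k(x,y)$ on $U\times U$, holomorphic in $x$ and antiholomorphic in $y$. If $Z\in X$ is supported in $U$, then $k$ restricts to an element of $\mathcal O_Z\otimes\overline{\mathcal O_Z}$. In a local holomorphic frame of the tautological bundle, whose fibre at $Z$ is $\mathcal O_Z$, this element is a $d\times d$ matrix $[k](Z)$. We use the following facts.

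- A change of frame replaces $[k]$ by $A[k]A^*$, with $A$ holomorphic. If $k(y,x)=\overline{k(x,y)}$, then $[k]$ is Hermitian.
- For holomorphic $u$, let $M_u$ be multiplication by $u$ on $\mathcal O_Z$. Then $[u(x)\,k\,\overline{u'(y)}]=M_u[k]M_{u'}^*$. Also $\operatorname{tr}M_u=\hat u$ and $\det M_u=\prod u(x_i)$. In particular, $\hat h$ is pluriharmonic on $X$ when $h$ is pluriharmonic.
- Locally uniform convergence of kernels implies $C^\infty_{\rm loc}$ convergence of their matrices. This follows from Cauchy's formula, applied to the commuting operators of multiplication by local coordinates.

### 3.2. The flat model

Give $\mathbb C^n$ the form $\omega_0=i\partial\bar\partial|z|^2$. For $m\le d$, on $Y_m=(\mathbb C^n)^{[m]}$ put
$$G_0=[e^{z\cdot\bar w}],\qquad \Omega^0_m=i\partial\bar\partial\log\det G_0.$$

**Lemma 3.2.** The matrix $G_0$ is positive definite, and $\Omega_m^0$ is Kähler. For real linear functions $\lambda,\lambda'$ on $\mathbb C^n$, we have $\{\hat\lambda,\hat\lambda'\}=m\{\lambda,\lambda'\}$.

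*Proof.* We have $e^{z\cdot\bar w}=\sum_\kappa z^\kappa\bar w^\kappa/\kappa!$, and the monomials span $\mathcal O_Z$. Hence $G_0>0$.

By the Cauchy–Binet formula, $\det G_0=\sum_I|s_I|^2$. Here $I$ runs over sets of $m$ monomials, and the $s_I$ are the Plücker coordinates of the quotient $\mathbb C[z]\to\mathcal O_Z$, up to positive constants. Finitely many of them define an immersion into projective space, because $T_ZY_m=\operatorname{Hom}(I_Z,\mathcal O_Z)$ and $I_Z$ is generated in bounded degree. The Levi form
$$\sum_{I<J}|s_I\,ds_J-s_J\,ds_I|^2\Big/\Big(\sum_I|s_I|^2\Big)^2$$
is therefore positive definite.

On the dense set of reduced subschemes, in the frame given by evaluation at the points,
$$\log\det G_0=\sum_i|x_i|^2+R,\qquad R=\log\det\big(e^{x_i\cdot\bar x_k-|x_i|^2/2-|x_k|^2/2}\big)_{i,k}.$$
A simultaneous translation conjugates the last matrix by a diagonal unitary matrix. So $R$ is invariant under all complex translations, and $i\partial\bar\partial R$ vanishes when contracted with a translation field. Thus $\xi_{\hat\lambda}$ is the simultaneous translation by $\xi_\lambda$. This gives the formula on a dense set, and hence everywhere. ∎

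### 3.3. The construction

Fix a finite-dimensional space $E\ni1$ of real-analytic functions on $M$. Every point has arbitrarily small neighbourhoods $B$ that are balls with the following properties.

- On $B$ we have $\omega=i\partial\bar\partial\psi$.
- The function $\psi$ and every $f\in E$ are the diagonal values of kernels $\psi(x,y)$ and $f(x,y)$ on $B$. Moreover $|f(x,y)-f(x)|\le C_f\operatorname{dist}(x,y)$.
- Calabi's diastasis $D(x,y)=\psi(x)+\psi(y)-2\operatorname{Re}\psi(x,y)$ satisfies $D(x,y)\ge c\operatorname{dist}(x,y)^2$ for some $c>0$.

Near the diagonal, $D$ is independent of the choice of $\psi$ and is $O(\operatorname{dist}^2)$.

Cover $M^{(d)}$ by finitely many sets $U_\alpha^{(d)}$, where each $U_\alpha$ is a finite disjoint union of such balls, with potential $\psi_\alpha$. Choose a subordinate partition of unity $\rho_\alpha$ whose members extend smoothly to a projective space containing $M^{(d)}$.

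For $\varepsilon>0$ define a kernel on $U_\alpha$ by
$$K_\alpha(x,y)=\exp\big(\varepsilon^{-2}\psi_\alpha(x,y)\big)$$
if $x,y$ lie in the same ball, and $K_\alpha(x,y)=0$ otherwise. Put $G_\alpha=[K_\alpha]$. We show in §3.4 that $G_\alpha>0$ on the support of $\rho_\alpha$ for small $\varepsilon$. Granting this, define
$$h_\alpha=\log\det G_\alpha-\varepsilon^{-2}\hat\psi_\alpha,$$
$$\Omega_\varepsilon=i\partial\bar\partial\Big(\hat\psi_\alpha+\varepsilon^2\sum_\gamma\rho_\gamma h_\gamma\Big)\quad\text{over }U_\alpha^{(d)},\tag{3.1}$$
$$Q_\varepsilon f=\sum_\gamma\rho_\gamma\operatorname{tr}\big([fK_\gamma]\,G_\gamma^{-1}\big)\qquad(f\in E).$$

The potential in (3.1) equals $\sum_\gamma\rho_\gamma(\varepsilon^2\log\det G_\gamma+\hat\psi_\alpha-\hat\psi_\gamma)$. It is smooth, because $\hat\psi_\alpha-\hat\psi_\gamma$ is pluriharmonic. Changing $\alpha$ to $\alpha'$ and changing the frame alters it by the pluriharmonic function
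$$\hat\psi_{\alpha'}-\hat\psi_\alpha+\varepsilon^2\log|\det A|^2.$$
So $\Omega_\varepsilon$ is a well-defined closed $(1,1)$-form, and
$$[\Omega_\varepsilon]=a_0+\varepsilon^2a_1.\tag{3.2}$$
The class $a_0$ is defined by the cocycle $\hat\psi_{\alpha'}-\hat\psi_\alpha$, and $a_1$ is a fixed multiple of the first Chern class of the tautological bundle. Neither depends on the cover or on $E$.

The function $Q_\varepsilon f$ is real, smooth and independent of the frame, and $Q_\varepsilon1=d$.

Finally, a real harmonic $1$-form $\sigma$ on $M$ is locally $dh$ with $h$ pluriharmonic. The local forms $d\hat h$ define a smooth closed $1$-form $\hat\sigma$ on $X$. We allow closed $1$-forms in Poisson brackets by using local primitives.

**Lemma 3.3.** For small $\varepsilon$, these objects are defined and $\Omega_\varepsilon$ is Kähler. For $f,f'\in E$ and harmonic $\sigma$, as $\varepsilon\to0$,
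$$Q_\varepsilon f\to\hat f,\qquad\{Q_\varepsilon f,Q_\varepsilon f'\}\to\widehat{\{f,f'\}},\qquad\{\hat\sigma,Q_\varepsilon f\}\to\widehat{\{\sigma,f\}}$$
uniformly on $X$. The brackets on the left are those of $\Omega_\varepsilon$.

### 3.4. Proof of Lemma 3.3

It suffices to show that every sequence of pairs $(\varepsilon,Z)$, with $\varepsilon\to0$ and $Z\in X$, has a subsequence along which the assertions hold at the points $Z$. We omit the sequence index.

**Clusters.** After passing to a subsequence, $Z$ is a disjoint union of subschemes $Z_a$ of fixed lengths $m_a$ with the following properties. Each $Z_a$ is supported within $O(\varepsilon)$ of a point $p_a$. Each $p_a$ converges to a point $p_a^\infty$. For $a\ne b$,
$$R_{ab}=\operatorname{dist}(p_a,p_b)/\varepsilon\to\infty.$$
The limits $p_a^\infty$ need not be distinct.

Choose holomorphic coordinates near $p_a^\infty$ in which $\omega=\omega_0$ at that point, and put $s_a(z)=p_a+\varepsilon z$. By properness of the Hilbert–Chow map, we may assume that $(s_a^{-1}Z_a)_a$ converges in $Y=\prod_aY_{m_a}$.

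Let $V$ be a small relatively compact neighbourhood of the limit. The maps $s_a$ eventually induce holomorphic open embeddings $\iota:V\to X$. We pull everything back by $\iota$, and use a fixed frame on $V$ adapted to the decomposition into clusters.

The holomorphic maps $\pi\iota$ converge uniformly to the constant $z_\infty=\sum m_ap_a^\infty$. Therefore $\rho_\gamma\to\rho_\gamma(z_\infty)$ in $C^\infty_{\rm loc}(V)$. Only indices $\gamma$ with $z_\infty\in\operatorname{supp}\rho_\gamma$ eventually contribute. Fix such a $\gamma$ and write $\psi=\psi_\gamma$.

**The rescaled kernel.** Put
$$u_a(x)=\exp\Big(-\varepsilon^{-2}\big(\psi(x,p_a)-\tfrac12\psi(p_a)\big)\Big).$$
With $x=s_a(z)$ and $y=s_b(w)$, put
$$k_{ab}(z,w)=u_a(x)\,K_\gamma(x,y)\,\overline{u_b(y)}.$$
For $a=b$, Taylor's formula gives
$$k_{aa}=\exp\Big(\varepsilon^{-2}\big(\psi(x,y)-\psi(x,p_a)-\psi(p_a,y)+\psi(p_a,p_a)\big)\Big)\longrightarrow e^{z\cdot\bar w}$$
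locally uniformly. For $a\ne b$, either $k_{ab}=0$, or, for bounded $z$ and $w$,
$$|k_{ab}|^2=\exp\Big(\varepsilon^{-2}\big(D(x,p_a)+D(y,p_b)-D(x,y)\big)\Big)\le C'e^{-c'R_{ab}^2}.\tag{3.3}$$

Let $u$ equal $u_a$ on the $a$-th cluster. The matrix $\tilde G_\gamma=M_uG_\gamma M_u^*$ has blocks $[k_{ab}]$. It therefore converges in $C^\infty_{\rm loc}(V)$ to the block-diagonal matrix whose blocks are the matrices $G_0$ of the $Y_{m_a}$. In particular $G_\gamma(Z)>0$ eventually. This proves the positivity assumed in §3.3.

**The form.** We have $\log|u_a(x)|^2=\varepsilon^{-2}(D(x,p_a)-\psi(x))$. Let $\delta$ be the function on $V$ obtained by summing $D(x,p_a)$ over all $a$ and all points $x$ of the $a$-th cluster, with multiplicity. Then $\delta$ is independent of $\gamma$, the function $\hat\psi_\alpha-\delta$ is pluriharmonic, and
$$h_\gamma=\log\det\tilde G_\gamma-\varepsilon^{-2}\delta.$$
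Substituting in (3.1) gives
$$\varepsilon^{-2}\Omega_\varepsilon=i\partial\bar\partial\sum_\gamma\rho_\gamma\log\det\tilde G_\gamma\longrightarrow\bigoplus_a\Omega^0_{m_a}\tag{3.4}$$
in $C^\infty_{\rm loc}(V)$. So $\Omega_\varepsilon$ is eventually positive at $Z$.

**The functions.** Let $F$ be the diagonal matrix equal to $f(p_a)$ on the $a$-th block. Then
$$\varepsilon^{-1}\Big(\operatorname{tr}\big([fK_\gamma]G_\gamma^{-1}\big)-\operatorname{tr}F\Big)=\operatorname{tr}\big(N\tilde G_\gamma^{-1}\big),$$
where $N=\varepsilon^{-1}\big(M_u[fK_\gamma]M_u^*-F\tilde G_\gamma\big)$. The blocks of $N$ are the matrices of the kernels
$$\varepsilon^{-1}\big(f(x,y)-f(p_a)\big)k_{ab}.$$

For $a\neq b$, the factor in front of $k_{ab}$ is $O(1+R_{ab})$, so the block tends to zero by (3.3).

For $a=b$, write the differential of $f$ at $p_a^\infty$ as $\lambda_a=l_a+\bar l_a$, with $l_a$ complex linear. The kernel tends to $(l_a(z)+\overline{l_a(w)})e^{z\cdot\bar w}$, whose matrix is $M_{l_a}G_0+G_0M_{l_a}^*$. Multiplying by $G_0^{-1}$ and taking the trace gives $\hat\lambda_a$.

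The limit is independent of $\gamma$, and $\sum\rho_\gamma=1$. Hence
$$\varepsilon^{-1}\Big(Q_\varepsilon f-\sum_am_af(p_a)\Big)\longrightarrow\sum_a\hat\lambda_a\quad\text{in }C^\infty_{\rm loc}(V).\tag{3.5}$$
In particular $Q_\varepsilon f(Z)-\hat f(Z)\to0$.

**The brackets.** A Poisson bracket is unchanged if the form is divided by $\varepsilon^2$ and both functions are divided by $\varepsilon$. So (3.4), (3.5) and Lemma 3.2 give
$$\{Q_\varepsilon f,Q_\varepsilon f'\}(Z)\longrightarrow\sum_am_a\{f,f'\}(p_a^\infty)=\lim\widehat{\{f,f'\}}(Z).$$

If $h$ is a local pluriharmonic primitive of $\sigma$, then (3.5) also holds with $h,\hat h$ in place of $f,Q_\varepsilon f$. Indeed, the convergence is uniform by Taylor's formula, and all the functions involved are pluriharmonic. This gives the last assertion. ∎

### 3.5. Proof of Proposition 3.1

Let $E_j$ be the span of the first $j$ eigenfunctions of the Laplacian of $M$; these are real-analytic. Let $A_j$ be the $L^2$-projection onto $E_j$. Then $A_jf\to f$ in $C^1$, uniformly on bounded subsets of $C^\infty(M)$.

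Apply Lemma 3.3 with $E=E_j$. By finite dimensionality, we can choose $\varepsilon_j\le1$ so that its three errors are at most $1/j$ for all $f,f'\in E_j$ and harmonic $\sigma$ of sup norm at most $1$. Put
$$\Omega_j=\Omega_{\varepsilon_j},\qquad Q_j=Q_{\varepsilon_j}A_j.$$

A symplectic vector field $\xi$ corresponds to a closed form $df+\sigma$ with $\sigma$ harmonic. Let $\xi^j$ correspond to $dQ_jf+\hat\sigma$. The required limits follow, and (3.2) bounds the classes $[\Omega_j]$. ∎

## 4. Proof of Theorem C

Take the data of Proposition 3.1. The numbers $\Omega_j(\beta_0)$ are bounded. So Lemma 2.2 and Proposition 2.3 give functionals $\zeta_j$ on $(X,\Omega_j)$ that satisfy (Z1)–(Z6) with one constant $C$. The rest of this section applies to any such sequence $\zeta_j$.

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. For continuous $F$ on $[0,1]\times M^{(d)}$, and for a Hamiltonian $H$ on $M$, put
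$$\mathcal Z(F)=\lim_{\mathcal U}\zeta_j(F\circ\pi),\qquad\zeta_M(H)=\tfrac1d\,\mathcal Z(\hat H).$$
The limit exists because $|\zeta_j(F\circ\pi)|\le\|F\|$.

**Lemma 4.1.** Let $\xi_t$, $t\in[0,1]$, be a smooth family of symplectic vector fields on $M$, with flow $\phi_t$. Let $\phi_t^j$ be the flow of $\xi^j_t$, and let $\phi_t^{(d)}$ be the homeomorphism of $M^{(d)}$ induced by $\phi_t$. Then
$$\pi\circ(\phi^j_t)^{\pm1}\to(\phi_t^{(d)})^{\pm1}\circ\pi$$
uniformly on $[0,1]\times X$.

*Proof.* For $f\in C^\infty(M)$ put $f_t=f\circ\phi_t^{-1}$, so that $\partial_tf_t+\xi_tf_t=0$. By Proposition 3.1,
$$\frac{d}{dt}\big((Q_jf_t)\circ\phi_t^j\big)=\big(Q_j\partial_tf_t+\xi_t^j(Q_jf_t)\big)\circ\phi_t^j\longrightarrow0$$
uniformly. Hence $\hat f\circ(\phi_t^{(d)})^{-1}\circ\pi\circ\phi_t^j\to\hat f\circ\pi$ uniformly. The functions $\hat f$ separate the points of the compact space $M^{(d)}$. So $(\phi_t^{(d)})^{-1}\circ\pi\circ\phi_t^j\to\pi$ uniformly, which gives both claims. ∎

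**Lemma 4.2.** The functional $\zeta_M$ satisfies (Z1)–(Z5) on $M$.

*Proof.* Properties (Z1) and (Z3) pass directly to the limit, and (Z5) follows from Lemma 4.1. The same lemma shows that
$$Q_jH\,\#\,Q_jK\to\widehat{H\#K}$$
uniformly. This gives (Z4), with constant $C/d$.

For (Z2), property (Z1) lets us assume that the Hamiltonians have mean zero at each time. Suppose that $H_0$ and $H_1$ generate the same element of $\widetilde{\mathrm{Ham}}(M)$, and choose a smooth homotopy $\phi_{s,t}$ between their flows with fixed endpoints. Let $H_{s,t}$ and $K_{s,t}$ be its mean-zero generators in the directions $t$ and $s$. Then $K_{s,0}=K_{s,1}=0$, and Banyaga's identity reads
$$\partial_sH-\partial_tK+\{K,H\}=0.$$
Put $H'=Q_jH$ and $K'=Q_jK$. By Proposition 3.1,
$$R_j:=\partial_sH'-\partial_tK'+\{K',H'\}\longrightarrow0$$
uniformly.

Let $\chi_{s,t}$ be the flow of $K'$ in the variable $s$, with $\chi_{0,t}=\mathrm{id}$. For each $s$, the path $t\mapsto\chi_{s,t}$ is a contractible loop. By the same identity, this loop is generated by the solution $L_{s,t}$ of
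$$\partial_sL+\{K',L\}=\partial_tK',\qquad L_{0,t}=0.$$
Since $K'$ vanishes at $t=0,1$, the integral of $L_s$ over $[0,1]\times X$ is zero.

The Hamiltonian $F_{s,t}=(H'_{s,t}-L_{s,t})\circ\chi_{s,t}$ generates $\chi_{s,t}^{-1}\phi^t_{H'_s}$. So $\zeta_j(F_s)=\zeta_j(H'_s)$ by (Z2) on $X$. Moreover $\partial_sF=R_j\circ\chi$. By (Z1),
$$|\zeta_j(Q_jH_1)-\zeta_j(Q_jH_0)|\le\|R_j\|\to0.$$
Hence $\zeta_M(H_0)=\zeta_M(H_1)$. ∎

It follows that
$$\mu(\tilde\phi_H)=\int_0^1\!\!\int_MH_t\,\omega^n\,dt-\zeta_M(H)\int_M\omega^n\tag{4.1}$$
is a well-defined Lipschitz homogeneous quasimorphism on $\widetilde{\mathrm{Ham}}(M)$.

If $|H_t|\le f$ for all $t$, then $|\zeta_M(H)|\le\zeta_M(f)$. We therefore have the following test.

> **(∗)** If $\zeta_M(f)=0$ for all $0\le f\in C_c^\infty(U)$, then $\mu$ is Calabi on $U$.

**Lemma 4.3.** Let $f_0,\dots,f_k\in C^\infty(M)$ Poisson commute, and put $\Phi=(\hat f_0,\dots,\hat f_k):M^{(d)}\to\mathbb R^{k+1}$. There is a probability measure $m$ on the image of $\Phi$ such that $\mathcal Z(u\circ\Phi)=\int u\,dm$ for all continuous $u$. In particular, $\zeta_M(\sum f_i)=\sum\zeta_M(f_i)$.

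*Proof.* For polynomials $u$ and $u'$, put $F_j=u(Q_jf_0,\dots,Q_jf_k)$, and define $F_j'$ in the same way from $u'$. Proposition 3.1 and the chain rule give $\|\{F_j,F'_j\}\|\to0$. So for fixed $s>0$,
$$\|sF_j\#sF_j'-s(F_j+F_j')\|\le s^2\|\{F_j,F'_j\}\|\to0.$$
By (Z4) and homogeneity,
$$s\,\big|\mathcal Z((u+u')\circ\Phi)-\mathcal Z(u\circ\Phi)-\mathcal Z(u'\circ\Phi)\big|\le C.$$
Let $s\to\infty$ and use the density of polynomials. The functional $u\mapsto\mathcal Z(u\circ\Phi)$ is then linear, positive and normalized, so the Riesz theorem applies. ∎

**Lemma 4.4.** Let $f\ge0$ be smooth. Let $\theta_0=\mathrm{id},\theta_1,\dots,\theta_d$ carry $\operatorname{supp}f$ to pairwise disjoint sets. Then $\zeta_M(f)=0$ in each of the following cases:

1. all $\theta_i$ are Hamiltonian;
2. all $\theta_i$ lie in $\mathrm{Symp}_0(M)$, and all $\zeta_j$ satisfy (Z7).

*Proof.* Apply Lemma 4.3 to the functions $f_i=f\circ\theta_i^{-1}$. Any $d$ points miss one of the $d+1$ supports. So every point $(x_0,\dots,x_d)$ in the image of $\Phi$ satisfies $\min_ix_i=0$.

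*Case 1.* Fix $i\geq1$ and $r\in\mathbb Q$. Let $u$ be continuous, with compact support in $\{x_0>r>x_i\}$. Since $\hat f_i\circ\theta_i^{(d)}=\hat f_0$, the map $\theta_i^{(d)}$ displaces the compact set $A=\Phi^{-1}(\operatorname{supp}u)$.

By Lemma 4.1, $\pi^{-1}(A)$ is Hamiltonianly displaceable in $(X,\Omega_j)$ for large $j$. So $\int u\,dm=0$ by (Z6). As $r$ and $u$ are arbitrary, $x_0\le x_i$ holds $m$-almost everywhere for every $i$. Thus $x_0=0$ almost everywhere, and $\zeta_M(f)=0$.

*Case 2.* By (Z7), every coordinate has variance zero, so $m$ is a point mass. Its coordinates $d\,\zeta_M(f_i)$ are all equal, by (Z5). One of them is zero, so all are. ∎

Case 1 and (∗) show that $\mu$ is $d$-Calabi. This proves Theorem C. ∎

## 5. Proof of Theorem A

Give $\Sigma$ a complex structure and put $d=2g-2$. Then $X=\Sigma^{[d]}=\Sigma^{(d)}$.

The quantum cohomology of symmetric products of curves was studied by Bertram and Thaddeus [BT]. We need only one idempotent, which we compute directly. It is the counterpart of the exceptional object in Toda's decomposition [T] of the derived category of $X$.

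By Riemann–Roch, the Abel–Jacobi map $X\to\mathrm{Pic}^d(\Sigma)$ is a $\mathbb P^{g-2}$-bundle away from the canonical class $K_\Sigma$. The remaining fibre is $P=|K_\Sigma|\cong\mathbb P^{g-1}$.

At a divisor $Z\in P$, the normal space of $P$ is the kernel of $H^1(\mathcal O)\to H^1(\mathcal O(Z))$. By Serre duality, this is the annihilator of the line in $H^0(K_\Sigma)$ that defines $Z$. So the normal bundle fits into an exact sequence
$$0\to N_P\to\mathcal O_P^{\,g}\to\mathcal O_P(1)\to0.$$
If $\ell$ is the class of a line in $P$, it follows that
$$c_1(X)\cdot\ell=g-1,\qquad P\cdot P=(-1)^{g-1}.$$

Let $\eta$ be the class of the divisor $x+\Sigma^{(d-1)}$. It restricts to the hyperplane class on every fibre. For $0\le k\le g-1$, let $p_k$ be Poincaré dual to a linear $\mathbb P^k\subset P$.

A linear $\mathbb P^k$ in any other fibre also has class $p_k$. Indeed, nearby fibres lie in a tubular neighbourhood of $P$, whose homology is detected by the powers of $\eta$. Every rational curve lies in a fibre, so its class is a multiple of $\ell$.

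**Lemma 5.1.** Let $\Omega$ be any Kähler form on $X$, and put $q=T^{\Omega(\ell)}$. Then $QH_0(X,\Omega)$ has a factor $\Lambda e$ with $\Delta(e)=(-1)^{g-1}q^2$. In particular, $\nu(\Sigma^{(2g-2)})\ge1$.

*Proof.* A genus-zero stable map that meets a fibre lies in that fibre. So the classes supported on a given fibre form an ideal for the quantum product. Thus
$$I=\langle p_0,\dots,p_{g-1}\rangle\quad\text{and}\quad I_0=\langle p_0,\dots,p_{g-2}\rangle$$
are ideals. The coefficient of $q^m$ in $\eta*p_k$ is a class of complex dimension $k-1+m(g-1)$. We claim that
$$w=qp_{g-1}-p_0$$
spans an ideal.

Suppose that $g\ge3$. The dimension count, in $I_0$ for $k\le g-2$ and in $I$ for $k=g-1$, gives
$$\eta*p_k=p_{k-1}\quad(k\ge1),\qquad\eta*p_0=c\,q\,p_{g-2},$$
where $c=\langle\eta,\mathrm{pt},\eta^{g-2}\rangle_\ell$. Lines in a general fibre are unobstructed, and exactly one passes through two given points of that fibre. So $c=1$. The kernel of $\eta*$ on $I$ is an ideal, and it is spanned by $w$.

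Suppose that $g=2$. Then $X$ is the blow-up of an abelian surface, with exceptional curve $P$. We have $\eta*p_0=0$ and
$$\eta*p_1=p_0+(\eta\cdot\ell)(P\cdot\ell)\,q\,p_1=-w.$$
So $w$ spans the ideal $\eta*I$.

In both cases $w*w$ is a multiple of $w$. Since $\int w=-1$ and $\int w*w=\int w\cup w=(-1)^{g-1}q^2$, we get $w*w=(-1)^gq^2w$. So $e=(-1)^gq^{-2}w$ is the required idempotent. The bound on $\nu$ follows because the number of factors can only drop under specialization. ∎

Now run §4 with $b=0$ and these idempotents. The constants $4v(\Delta(e))=8\,\Omega_j(\ell)$ are bounded, and (Z7) holds.

Only classical Floer theory is involved here. The group $H^2(X;\mathbb R)$ is spanned by $\eta$ and by products of classes of degree one, so each $(X,\Omega_j)$ is spherically monotone.

The group $\mathrm{Ham}(\Sigma)$ is simply connected [Po, §7.2]. So (4.1) is a Lipschitz homogeneous quasimorphism on $\mathrm{Ham}(\Sigma)$ itself. It remains to prove the Calabi properties.

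**Non-separating annuli.** Let $A$ be the interior of a smoothly embedded non-separating annulus. Identify it with $(\mathbb R/\mathbb Z)\times(0,a)$, with $\omega=dx\wedge dy$. Let $f=f(y)\ge0$ have compact support in $A$.

The core of $A$ is homologically non-trivial. Hence some closed $1$-form on $\Sigma$ equals $dx$ near $\operatorname{supp}f$. For short times, the corresponding symplectic flow translates $y$ there.

Write $f$ as a finite sum of non-negative functions of $y$ with very thin supports. Each summand satisfies case 2 of Lemma 4.4. The summands Poisson commute, so $\zeta_\Sigma(f)=0$ by Lemma 4.3. Every non-negative function in $C_c^\infty(A)$ is dominated by such an $f$. By (∗), $\mu$ is Calabi on $A$.

**Discs.** Given a closed disc, join it by an arc to a non-separating simple closed curve disjoint from it. A regular neighbourhood of the union is a non-separating annulus containing the disc. So $\zeta_\Sigma$ vanishes on functions supported in the disc, and $\mu$ is Calabi on every open disc.

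**Displaceable sets.** Let $U$ be displaceable, and let $0\le f\in C^\infty_c(U)$. Choose a compact subsurface $W\subset U$ containing $\operatorname{supp}f$ in its interior.

A non-contractible simple closed curve is not Hamiltonianly displaceable. So every simple closed curve in $W$ bounds a disc in $\Sigma$. Each component of $W$ then lies in the disc bounded by one of its boundary circles. Otherwise it would be the complement of those discs, and it would contain a non-contractible simple closed curve.

Thus $f$ is a finite sum of disjointly supported functions, each supported in a disc. By Lemma 4.3, $\zeta_\Sigma(f)=0$. By (∗), $\mu$ is Calabi on $U$. This proves Theorem A. ∎

## 6. Proof of Theorem B

### 6.1. Counting field factors in the Grothendieck ring

We use the following theorems of Iritani [I, Theorem 1.1 and Corollary 1.2] and Iritani–Koto [IK, Theorem 1.7 and Corollary 1.8]. Consider one of two situations, with all varieties smooth and projective.

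- $\tilde X$ is the blow-up of $B$ along $Z$, of codimension $r\ge2$, and $(X_1,\dots,X_r)=(B,Z,\dots,Z)$.
- $\tilde X=\mathbb P(V)$ for a vector bundle $V$ of rank $r\geq2$ on $B$, and $(X_1,\dots,X_r)=(B,\dots,B)$.

Then there is an invertible formal change of variables $\tilde t\mapsto(t_1,\dots,t_r)$ whose differential is a ring isomorphism
$$(H^*(\tilde X),*_{\tilde t})\cong\bigoplus_i(H^*(X_i),*_{t_i}).\tag{6.1}$$
It is defined over a ring $\mathbb C((\mathfrak q^{-1/s}))[[q]]$, where $q$ is the Novikov variable of $B$. The graded Novikov ring of $\tilde X$ embeds in this ring. The Novikov monomial of a class $\beta$ on $X_i$ maps to $q^{\beta'}$ times a power of $\mathfrak q$, where $\beta'$ is the image of $\beta$ in $B$.

The idea of combining (6.1) with Bittner's presentation of the Grothendieck ring is taken from [KKPY]. Write $\mathbb L=[\mathbb A^1]$.

**Proposition 6.1.** The function $\nu$ extends to a group homomorphism $\nu:K_0(\mathrm{Var}_{\mathbb C})\to\mathbb Z$, and $\nu(\mathbb Lx)=\nu(x)$.

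*Proof.* In (6.1), set the odd variables to zero, take even parts, and take curve classes modulo torsion. We check that each base change from $R_{X_i}$ is injective.

Since the change of variables is invertible, we can write $t_i=t_i^\circ+\tau_i$, where the $\tau_i$ are independent formal variables and $t_i^\circ$ does not involve them. Take a non-zero series (2.1). Consider the terms of its image of lowest $q$-degree with respect to an ample class of $B$. They form a finite sum over distinct classes $\beta$. The summand for $\beta$ is $e^{\tau_{i,2}\cdot\beta}$ times a non-zero polynomial in $\tau_{i,+}$. This sum is non-zero, by the linear independence of exponentials.

The base change from $R_{\tilde X}$ is injective too. Counting one-dimensional factors in (6.1) therefore gives
$$\nu(\mathrm{Bl}_ZB)=\nu(B)+(r-1)\nu(Z),\qquad\nu(\mathbb P(V))=r\,\nu(B).$$
If $E$ is the exceptional divisor, it follows that $\nu(\mathrm{Bl}_ZB)-\nu(E)=\nu(B)-\nu(Z)$.

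By Bittner's theorem [Bi], the group $K_0(\mathrm{Var}_{\mathbb C})$ is generated by the classes of smooth projective varieties, subject exactly to the relations $[\mathrm{Bl}_ZB]-[E]=[B]-[Z]$. So $\nu$ extends. The last assertion follows from $\nu(\mathbb P^1\times B)=2\nu(B)$. ∎

### 6.2. Hilbert schemes of projective bundles over a curve

Let $\mathcal P\subset K_0(\mathrm{Var}_{\mathbb C})$ be the set of finite sums of classes $\mathbb L^k[Y]$, with $k\geq 0$ and $Y$ smooth and projective. It is closed under sums and products. By Proposition 6.1, $\nu\ge0$ on $\mathcal P$.

We use the following identities from [Gö]. The series $\mathsf Z_{[Y]}(u)=\sum_m[Y^{(m)}]u^m$ depends only on $[Y]$, and
$$\mathsf Z_{x+y}=\mathsf Z_x\,\mathsf Z_y,\qquad \mathsf Z_{\mathbb Lx}(u)=\mathsf Z_x(\mathbb Lu).$$
For a smooth projective surface $S$,
$$[S^{[d]}]=\sum_{a_1+2a_2+\dots=d}\mathbb L^{\,d-\sum a_i}\prod_i[S^{(a_i)}].\tag{6.2}$$

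Let $M=\mathbb P(V)$ be a projective bundle of complex dimension $n$ over a curve $\Sigma$ of genus $g\ge2$. Then $[M]=[\Sigma](1+\mathbb L+\dots+\mathbb L^{n-1})$. So
$$\mathsf Z_{[M]}(u)=\prod_{k=0}^{n-1}\mathsf Z_{[\Sigma]}(\mathbb L^ku).$$
All symmetric products of $\Sigma$ are smooth and projective. Hence
$$[M^{(m)}]\in[\Sigma^{(m)}]+\mathcal P\quad\text{for every }m.$$

Put $d=2g-2$. If $n=2$, then (6.2) gives $[M^{[d]}]\in[\Sigma^{(d)}]+\mathcal P$.

If $g=2$ and $n$ is arbitrary, then $d=2$. The variety $M^{[2]}$ is obtained from $M^{(2)}$ by replacing the diagonal with $\mathbb P(TM)$. So
$$[M^{[2]}]=[M^{(2)}]+[M](\mathbb L+\dots+\mathbb L^{n-1})\in[\Sigma^{(2)}]+\mathcal P.$$

In both cases Lemma 5.1 gives
$$\nu(M^{[d]})\ge\nu(\Sigma^{(d)})\ge1.$$
Theorem C now applies to every Kähler form on $M$.

### 6.3. Arbitrary symplectic forms

Let $\omega$ be any symplectic form on an oriented $S^2$-bundle $M$ over $\Sigma$. Since $g\ge1$, we can present $M$ as a flat $SO(3)$-bundle. Let $\sigma$ be the closed $2$-form given by the round area form on the fibres, and let $\tau$ be the pull-back of an area form on $\Sigma$.

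Then $[\omega]=a[\sigma]+b[\tau]$, and $ab\ne0$ because $[\omega]^2\ne0$. Choose the complex structures of the fibre and the base according to the signs of $a$ and $b$. Then $M$ becomes a holomorphic bundle $\mathbb P(V)$, and $a\sigma+b\tau$ is a Kähler form on it.

By Lalonde–McDuff [LM], cohomologous symplectic forms on $M$ are diffeomorphic. So $(M,\omega)$ is symplectomorphic to a manifold treated in §6.2. This proves Theorem B. ∎
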